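\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mh}{\widehat{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sN}{\mathsf N}

\title{Open intersection theories in all genera,\\ and the wave function of the closed theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

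\begin{document}
\maketitle

\begin{abstract}
We study systems of chains on the moduli spaces of surfaces with boundary which satisfy a boundary axiom and a forgetful axiom, modelled on the boundary conditions of open KdV and open $r$-spin theory. Under a nondegeneracy condition on the disk potential, we prove that the Fourier transform of the all-genus partition function of any such system is a vertex operator applied to its closed partition function. No semisimplicity, homogeneity or integrability is assumed.

When there is one type of boundary insertion, it follows that all open intersection numbers are determined by the closed theory and by disks with at most one internal marking. Conversely, we show that every solution of the open WDVV equations which is nondegenerate at the origin, over any cohomological field theory, comes from such a system of chains. We derive the universal genus one recursion, and show that the axioms force the Gelfand--Dikii formula of Buryak, Clader and Tessler in every genus. The virtual chains of open Gromov--Witten and $r$-spin theory are not constructed here.
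\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background on open intersection theories}

\subsubsection{Closed theories}
The potential of $\psi$-class integrals on $\Mb_{h,l}$ is the logarithm of a KdV tau-function \cite{Kon}, and the $r$-spin potential is the logarithm of a tau-function of the $r$th Gelfand--Dikii hierarchy \cite{FSZ}. Beyond these examples there is a structure theorem. By the work of Givental and Teleman \cite{Giv1,Tel}, a homogeneous semisimple cohomological field theory (CohFT) is determined by its genus zero part. This theorem uses only the formal properties of the virtual classes.

\subsubsection{The wave function conjecture}\label{sec GD}
Intersection theory on moduli of surfaces with boundary began with \cite{PST,Tes}. Its partition function is a transform of the KdV wave function \cite{Bur,BT}. The expected $r$-spin analogue is as follows. Let $x=T_1$, and let $L=\partial_x^r+\sum_{i\le r-2}a_i\partial_x^i$ and $\Phi$ solve
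\begin{equation}\label{eq GD}
\frac{\partial L}{\partial T_n}=\hbar^{n-1}[(L^{n/r})_+,L],\qquad
\frac{\partial\Phi}{\partial T_n}=\hbar^{n-1}(L^{n/r})_+\Phi,
\end{equation}
with $L=\partial_x^r+\hbar^{-r}rx$ and $\Phi=1$ at $T_{\ge2}=0$. Write $\log\Phi=\sum_{g\ge0}\hbar^{g-1}\phi_g$. The $r$-spin variable $t^a_d$, for $0\le a\le r-1$, is a constant multiple of $T_{a+1+rd}$; see \cite[\S2]{BCT3}. Put
\[
G_g(t,u):=(-r)^{\frac{g-1}2}\phi_g\Big|_{t^{r-1}_d\mapsto(t^{r-1}_d-r\delta_{d,0}u)/\sqrt{-r}}.
\]
Buryak, Clader and Tessler proved that the $r$-spin disk potential is $G_0(t,u)-G_0(t,0)$, where $u$ counts boundary markings \cite{BCT2}. They conjectured that $G_g$ is the open potential in each genus $g\ge1$ \cite{BCT3}. Tessler and Zhao constructed the theory for $g=1$ and proved this case, by way of a genus one topological recursion relation (TRR) \cite{TZ}.

\subsubsection{The general problem}
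The same TRR is expected for open Gromov--Witten theories whose disk potential satisfies the open WDVV equations of \cite{HS}; see \cite{ABB,TZ}. More generally, one would like an open counterpart of the Givental--Teleman theorem. Alexandrov, Basalaev and Buryak \cite{ABB} attached all-genus potentials to semisimple solutions of open WDVV, and predicted that geometric potentials are among them. Their construction is algebraic, and does not say what constrains a theory defined on the moduli spaces. The proofs in \cite{BT,TZ} rely on a matrix model and on special features of genus one. We refer to \cite{GKT} for a survey.

\subsection{This work: A reconstruction theorem}
We show that the wave function is forced by the boundary conditions. Definition~\ref{dfn theory} introduces an \emph{open intersection theory}. It consists of chains on the moduli spaces of stable surfaces, closed or with boundary, which play the role of virtual fundamental chains. Internal markings carry states in a vector space $V$ with a symmetric tensor $\eta=\sum_\mu e_\mu\otimes e^\mu$. Boundary markings carry states in a finite-dimensional space $U$, and there is a distinguished covector $\one\in U^\vee$, the unit. We call $\dim U$ the \emph{rank}. Rank one is the setting of the open WDVV equations.

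Such a theory has a closed descendent potential and an open potential,
\[
F^c(\mathbf t)=\sum_{h\ge0}\eps^{2h-2}F^c_h(\mathbf t),\qquad
F^o(t,u)=\sum_{g\ge0}\eps^{g-1}F^o_g(t,u).
\]
Here $\mathbf t\in V[[z]]$, where $z$ stands for the $\psi$-class, $t\in V$ and $u\in U$. Write
\[
F^o_0(t,u)=W(u)+\ell(u;t)+O(t^2),
\]
with $\ell$ linear in $t$. A \emph{branch} is a pair of series $0\ne s\in\zeta U[[\zeta]]$ and $\lambda\in\C[[\zeta]]$ such that
\begin{equation}\label{eq branch}
dW(s)=\lambda\one,\qquad \det W''(s)\ne0\ \text{ in }\C[[\zeta]].
\end{equation}
Then $\lambda$ is not constant, so the derivation $\partial_\lambda=\lambda'(\zeta)^{-1}\partial_\zeta$ of $\C((\zeta))$ is defined. Put
\begin{equation}\label{eq f}
I:=\sum_\mu\partial_\lambda\ell(s;e_\mu)\,e^\mu,\qquad
f=\sum_{m\ge0}f_mz^m:=-\sum_{m\ge0}(-z\partial_\lambda)^mI.
\end{equation}

\begin{thm}\label{thm main}
For every open intersection theory and every branch,
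\begin{equation}\label{eq main}
\log\int e^{F^o(t,u)-\lambda\one(u)/\eps}\,du
=\frac{W(s)-\lambda\one(s)+\ell(s;t)}{\eps}+c+F^c(t+\eps f)-F^c(t).
\end{equation}
The integral denotes the stationary phase expansion at $u=s$, defined in \eqref{eq stationary}. The term $c$ depends only on $\zeta$, and
\begin{equation}\label{eq c}
\partial_\lambda c=-\tfrac12\sum_\mu\partial_\lambda\ell(s;e_\mu)\,\partial_\lambda\ell(s;e^\mu).
\end{equation}
\end{thm}

The exponential of the right-hand side has the form of Sato's formula for a wave function, with $e^{F^c}$ as the tau-function. Equivalently, it is $e^{-F^c}$ times a vertex operator, of the kind used in \cite{Giv2}, applied to $e^{F^c}$. The theorem comes from an identity of homology classes, Theorem~\ref{thm cycle}.

In rank one we use $\one$ to identify $U$ with $\C$. If the series $W''$ is not zero, then $s=\zeta$, $\lambda=W'(\zeta)$ is a branch, and we obtain a classification of the potentials.

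\begin{thm}\label{thm class}
\begin{enumerate}
\item[(a)] In a theory of rank one with $W''\not\equiv0$, the potential $F^o$ is determined in all genera by $F^c$, $\eta$, $W$ and $\ell$.
\item[(b)] Let $V$, $\eta$ and $S_l$-equivariant linear maps $V^{\otimes l}\to H_{\mathrm{even}}(\Mb_{h,l};\C)$, for all stable $(h,l)$, be given. Let $W\in u^2\C[[u]]$ satisfy $W''(0)\ne0$, and let $\ell\in uV^\vee[[u]]$. Then there is a theory of rank one with these closed classes and these $W,\ell$.
\end{enumerate}
\end{thm}

Here are three consequences. Subscripts denote partial derivatives, and repeated Greek indices are summed.

\begin{cor}\label{cor wdvv}
Consider any CohFT on an even vector space $V$, with quantum product $c^\nu_{\alpha\beta}(t)$. Let $\mathcal F(t,u)$ be a power series without affine terms which satisfies the open WDVV equation
\begin{equation}\label{eq owdvv}
c^\nu_{\alpha\beta}\mathcal F_{\nu u}+\mathcal F_{\alpha\beta}\mathcal F_{uu}=\mathcal F_{\alpha u}\mathcal F_{\beta u},
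\end{equation}
and suppose $\mathcal F_{uu}(0,0)\ne0$. Then the CohFT extends to an open intersection theory with $F^o_0=\mathcal F$. All such extensions have the same potential in every genus.
\end{cor}

\begin{cor}\label{cor trr}
Consider a theory of rank one with $W''\not\equiv0$ whose closed part is the descendent theory of a CohFT, with variables $t^\alpha_d$. Put
\[
\mathcal X:=\frac{\partial}{\partial t^\alpha_{d+1}}
-\frac{\partial^2F^c_0}{\partial t^\alpha_d\partial t^\mu_0}\eta^{\mu\nu}\frac{\partial}{\partial t^\nu_0}
-\frac{\partial F^o_0}{\partial t^\alpha_d}\frac{\partial}{\partial u}.
\]
Then the genus zero TRR $\mathcal X\partial_uF^o_0=0$ implies the genus one TRR
$\mathcal XF^o_1=\frac12\,\partial^2F^o_0/\partial t^\alpha_d\partial u$.
\end{cor}

\begin{cor}\label{cor spin}
Consider a theory of rank one in which $V$ has a basis $\tau^a_d$, for $0\le a\le r-1$ and $d\ge0$, and $\eta=-r\sum_{a\le r-2}\tau^a_0\otimes\tau^{r-2-a}_0$. Suppose that
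\begin{enumerate}
\item the closed descendent numbers of genus $h$ are $(-r)^{h-1}$ times the $r$-spin numbers;
\item the disk numbers with at least one boundary marking are those of \cite{BCT2};
\item $F^o_g(0,u)=0$ for $g\ge1$, as the $r$-spin dimension constraint requires.
\end{enumerate}
Then $F^o_g=G_g$ for every $g\ge1$.
\end{cor}

The simplest theory with $W''(0)=0$ is given by the moduli spaces themselves.

\begin{prop}\label{prop fund}
There is a theory with $V=U=\C$, $\eta=1\otimes1$, $W=u^3/6$ and $\ell=ut$, in which every chain is a multiple of a fundamental chain and $F^c$ is the Witten--Kontsevich potential.
\end{prop}

For this theory Theorem~\ref{thm cycle} becomes Kontsevich's ribbon graph formula \cite{Kon}, which is thereby proved without Strebel differentials (Remark~\ref{rmk Kon}).

The idea of the proof of Theorem~\ref{thm main} is the following. The Feynman graphs of the integral index boundary strata, and the chains they carry add up to a cycle on a moduli space without boundary markings. Differentiating \eqref{eq branch} gives $W''(s)\partial_\lambda s=\one$, which says that the unit is exact. We place the state $\partial_\lambda s$ on one boundary circle and apply Stokes' theorem to an angular form. This moves the cycle to the locus where that circle is contracted to a point.

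\subsection{Discussion: Scope and related work}
\begin{itemize}
\item \underline{What is not proved:} Theorem~\ref{thm main} is, like Teleman's theorem, a statement about all systems satisfying certain axioms. We verify the axioms only for the theories of Theorem~\ref{thm class}(b) and Proposition~\ref{prop fund}. In particular, Corollary~\ref{cor spin} does not settle the existence part of the conjecture of \cite{BCT3}. For a Lagrangian submanifold, Hirschi and Hugtenburg \cite{HH} have constructed chain-level operations in all genera. To apply our results to them, one still needs a finite-dimensional model with a strict forgetful property.
\item \underline{The axioms:} The forgetful axiom is modelled on the boundary conditions of \cite{PST,BCT2}, and branches are families of bounding chains as in \cite{ST}. The boundary axiom is a form of the open-closed master equation \cite{Zwi,HVZ}; see \cite{Ulm} for a categorical version.
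\item \underline{The method:} The graph sum of \S\ref{sec feynman} adapts homotopy transfer for modular operads \cite{Bar,CL}. Costello \cite{Cos} obtained ribbon graph models of moduli spaces from surfaces with boundary. In physics, it is expected that integrating out open strings replaces holes by closed insertions \cite{GR,MRV}, and that branes act as vertex operators \cite{ADKMV}. Theorem~\ref{thm main} is a precise form of these expectations.
\end{itemize}

\subsection{Plan of the paper}
In \S\ref{sec review} we review the moduli spaces and state the axioms. In \S\ref{sec feynman} we construct the Feynman chains. In \S\ref{sec contract} we prove Theorems~\ref{thm main} and \ref{thm class}(a), and in \S\ref{sec cors} the corollaries. The existence statements are proved in \S\ref{sec exist}.

\section{Moduli of surfaces with boundary, and the axioms}\label{sec review}

\subsection{The moduli spaces}
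A \emph{type} $\Sigma$ is a diffeomorphism class of compact connected oriented surfaces of genus $h$ with $b\ge0$ boundary circles, $k$ boundary markings and $l$ internal markings, all labelled. Put
\[
n:=2h-2+b+l,\qquad g:=2h+b-1\quad(\text{if }b>0).
\]
The type is \emph{stable} if $2n+k>0$. An \emph{arc} is a component of the complement of the markings in $\partial\Sigma$, so an unmarked circle is an arc. A disk or a cylinder is \emph{bare} if $l=0$, and \emph{pointed} if $l=1$.

The moduli space $\Mb_\Sigma$ of stable surfaces is a compact, connected, orientable orbifold with corners \cite[\S4]{Liu}. Doubling gives it real analytic charts. They contain a smoothing parameter in $\mathbb R_{\ge0}$ for each boundary node and each contracted boundary, and a smoothing parameter $q\in\C$ for each internal node.

A \emph{graph} of $\Sigma$ is the topological type $\Gamma$ of a surface in $\Mb_\Sigma$ whose only singularities are boundary nodes. Its edges are the nodes. Its vertices are the components of the normalization, regarded as stable types in which the half-nodes are markings. Automorphisms of $\Gamma$ are required to fix the labels of $\Sigma$.

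\subsubsection{Necks}
An internal node is a \emph{neck} if it cuts off a disk, or a tree of disks, on which there is no other internal node, internal marking or contracted boundary. Let $\Mh_\Sigma$ be the real oriented blow-up of $\Mb_\Sigma$ along the loci of surfaces with a neck. In a chart, the parameter $q$ of each neck is replaced by its polar coordinates. If $k=0$ there are no necks, by stability.

The blow-up creates \emph{neck faces}. Each corresponds to a splitting of $\Sigma$ into two stable types $\Sigma',\Sigma''$, at least one of which is a pointed disk, and it is a circle bundle
\[
\nu\colon Y\to\Mh_{\Sigma'}\times\Mh_{\Sigma''}.
\]
We orient the fibres in the direction of decreasing $\arg q$. In this direction the markings of the pointed disk rotate along the orientation of $\partial\Sigma$. A bare cylinder has at most one neck face.

\begin{obs}\label{obs lift}
Suppose we glue boundary nodes or forget boundary markings. Every neck of the resulting surface was a neck before, and its parameter $q$ changes by a nowhere vanishing factor. So these maps lift to the blow-ups. In particular we have gluing maps
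\[
\gl\colon\Mh_\Gamma:=\prod_{v}\Mh_v\to\Mh_\Sigma.
\]
If a neck ceases to be a neck under such a map, then the lift is constant on the circles of the corresponding neck face.
\end{obs}

\begin{obs}\label{obs bundle}
Let $\Sigma^+$ be obtained from a stable $\Sigma$ by adding a marking $x$ on an arc. The forgetful map $\pi\colon\Mh_{\Sigma^+}\to\Mh_\Sigma$ is smooth and is a topological fibre bundle. Its fibre is a circle if the arc is an unmarked circle, and a closed interval otherwise, and it is oriented by $\partial\Sigma$.

Indeed, $\pi$ is proper and fails to be a submersion in only two ways. Where $x$ passes through a boundary node it is modelled on $(y,y')\mapsto yy'$, on $\mathbb R_{\ge0}^2$. Where forgetting $x$ turns a neck into a contracted boundary it is modelled on $(|q|,\arg q)\mapsto|q|^2$. Both models are topological products.
\end{obs}

\subsection{Chains}
A \emph{chain} is a complex current of finite mass, not necessarily of pure dimension. On an orbifold, chains and identities between them are understood in the charts. We write $C[\alpha]$ for the value of $C$ on a form, and $\partial C[\alpha]=C[d\alpha]$. Thus $C[1]$ is the degree of the zero-dimensional part. A chain is \emph{even} if it vanishes on forms of odd degree, and \emph{odd} if it vanishes on forms of even degree.

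Let $\pi$ be as in Observation~\ref{obs bundle}. An odd chain $C^+$ is a \emph{pull-back} of an even chain $C$ if
\begin{equation}\label{eq pullback}
C^+[\theta\wedge\pi^*\alpha]=C[(\pi_*\theta)\,\alpha]
\end{equation}
for every $1$-form $\theta$ and every form $\alpha$, where the continuous function $\pi_*\theta$ is the integral over the fibres. Taking $\theta$ pulled back from the base shows that $\pi_*C^+=0$. The basic example is the preimage of $C$, oriented with the fibre first. For the smooth circle bundle $\nu$ we denote by $\nu^!$ the adjoint of integration over the fibres, with the same convention.

\subsection{The axioms}
Fix a complex vector space $V$ with a symmetric tensor $\eta=\sum_\mu e_\mu\otimes e^\mu\in V\otimes V$. Fix a finite-dimensional space $U$, a nonzero $\one\in U^\vee$ and a symmetric bilinear form $Q\colon U\to U^\vee$, possibly zero. Following \cite{PST}, we call states in $U$ \emph{legal} and states in $U^\vee$ \emph{illegal}. For dual bases $u_a,u^a$ put
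\[
\Delta:=\sum_a(u_a\otimes u^a+u^a\otimes u_a).
\]

\begin{dfn}\label{dfn theory}
An \emph{open intersection theory} assigns a chain $C_\Sigma$ on $\Mh_\Sigma$ to each stable type whose internal markings carry states in $V$ and whose boundary markings carry states, at most one of them illegal. We display only the states under discussion, and write $C_\Gamma=\prod_vC_v$. The following are required.
\begin{enumerate}
\item (Symmetry) $C_\Sigma$ is multilinear in the states and compatible with relabelling. It is even if all boundary states are legal, and odd otherwise.
\item (Boundary) If all boundary states $u_p$ are legal, then
\begin{equation}\label{eq master}
\partial C_\Sigma=\sum_pC_\Sigma(Qu_p)
+\sum_{\Gamma}\frac{\gl_*C_\Gamma(\Delta)}{|\Aut\Gamma|}
+\sum_{Y}\sum_\mu\nu^!\big(C_{\Sigma'}(e_\mu)\times C_{\Sigma''}(e^\mu)\big).
\end{equation}
In the first sum the state $u_p$ at the marking $p$ is replaced by $Qu_p$. The second sum is over graphs with one edge, with $\Delta$ placed at the two half-nodes. The third is over neck faces.
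\item (Forgetful) If $\Sigma$ is stable, with legal states, and the new marking of $\Sigma^+$ carries $\one$, then $C_{\Sigma^+}(\one)$ is a pull-back of $C_\Sigma$.
\end{enumerate}
\end{dfn}

Each product in \eqref{eq master} has at most one odd factor, so the order of the factors is irrelevant. The form $Q$ stands for the unstable disk with two markings. In rank one the axioms say that along a boundary node the chain is pulled back by forgetting the illegal half-node, that it factorizes along necks, and that contracted boundaries contribute nothing. No factorization at other internal nodes is required, and none is asserted in Theorem~\ref{thm class}(b).

For $b=0$ the chains $C_\Sigma=C_{h,l}$ are cycles on $\Mb_{h,l}$. We set
\begin{gather*}
\langle v_1z^{d_1},\dots,v_lz^{d_l}\rangle_h:=C_{h,l}(v_1,\dots,v_l)\big[\psi_1^{d_1}\cdots\psi_l^{d_l}\big],\qquad
F^c(\mathbf t):=\sum_{h,l}\frac{\eps^{2h-2}}{l!}\langle\mathbf t,\dots,\mathbf t\rangle_h,\\
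F^o(t,u):=\frac{Q(u,u)}{2\eps}+\sum_{\Sigma:\,b>0}\frac{\eps^{g-1}}{b!\,k!\,l!}\,C_\Sigma(u,\dots,u;t,\dots,t)[1].
\end{gather*}
The sums are over stable types. The space $V$ may be infinite-dimensional, and open descendents are included by counting them among the internal states. This is the case in Corollaries~\ref{cor trr} and \ref{cor spin}. There $V$ has a basis $\tau^\alpha_d$, and $\tau^\alpha_dz^m$ has the same effect as $\tau^\alpha_{d+m}$ in closed correlators.

\section{Feynman chains}\label{sec feynman}

Fix a theory and a branch. Introduce a copy $\zeta_j$ of $\zeta$ for each \emph{colour} $j=1,\dots,b$, and write $s_j=s(\zeta_j)$, $\lambda_j=\lambda(\zeta_j)$ and $\partial_j=\partial/\partial\lambda_j$. Chains will be power series in the $\zeta_j$, divided by scalar series which do not vanish identically on the diagonal $\zeta_1=\dots=\zeta_b$.

\subsection{Dressed chains}
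Let $v$ be a stable type whose arcs are coloured. Add $m$ labelled \emph{extra} boundary markings in all possible ways, giving the state $s_j$ to those on arcs of colour $j$. Push the resulting chains forward to $\Mh_v$, and sum over $m\ge0$ with weights $1/m!$. We denote the sum by $C^s_v$.

The same procedure, applied to the unstable disk with two markings, gives the bilinear forms
\[
H_{ij}(u,u'):=Q(u,u')+\sum_{m+m'\ge1}C(u,\underbrace{s_i,\dots,s_i}_m,u',\underbrace{s_j,\dots,s_j}_{m'})[1],
\]
where the states of a bare disk are listed in cyclic order. We have $H_{ji}=H_{ij}^{\mathsf T}$ and $H_{jj}=W''(s_j)$. So $H_{ij}$ is invertible, by \eqref{eq branch}. If the arcs before and after a marking $p$ have colours $i$ and $j$, we write $H_p=H_{ij}$ and $H_pu=H_{ij}(\,\cdot\,,u)\in U^\vee$.

\begin{lem}\label{lem dressed}
The chains $C^s_v$ satisfy \eqref{eq master}, with $Qu_p$ replaced by $H_pu_p$.
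\end{lem}

\begin{proof}
Apply \eqref{eq master} to $v$ with its extra markings, and push forward to $\Mh_v$. At a boundary node, one side may become unstable when the extra markings are forgotten. This happens exactly when that side is a bare disk with at most one original marking, and it cannot happen on both sides. The map to $\Mh_v$ is then independent of the moduli of this disk. So the disk contributes its degree, which by parity vanishes unless its half-node is legal. The terms now fall into four groups.
\begin{enumerate}
\item $Q$ acts at an original marking $p$, or a node cuts off a bare disk whose only original marking is $p$. These terms add up to $C^s_v(H_pu_p)$.
\item $Q$ acts at an extra marking, or a node cuts off a bare disk with only extra markings. On an arc of colour $j$, these terms add up to the insertion of the illegal state $dW(s_j)=\lambda_j\one$ at a marking which is then forgotten. They vanish by the forgetful axiom.
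\item The remaining boundary nodes give the second sum of \eqref{eq master} for $C^s$.
\item A neck term vanishes if its neck does not survive in $\Mh_v$, by Observation~\ref{obs lift}. The other neck terms give the third sum for $C^s$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The graph sum}
Let $\Sigma$ be stable, and give its $j$th circle the colour $j$. The arcs of the vertices of any graph of $\Sigma$ inherit colours. If an edge has half-nodes $p,p'$, then $H_{p'}=H_p^{\mathsf T}$. Hence the \emph{propagator}
\[
P:=-H_p^{-1}\in U\otimes U,
\]
placed at $(p,p')$, does not depend on the order of the half-nodes. Define
\begin{equation}\label{eq Z}
Z_\Sigma:=\sum_\Gamma\frac{\gl_*C^s_\Gamma(P,\dots,P)}{|\Aut\Gamma|}.
\end{equation}
The sum is over all graphs of $\Sigma$, with a propagator on each edge. For $b=0$ we have $Z_\Sigma=C_\Sigma$.

\begin{prop}\label{prop dZ}
If all boundary states are legal, then
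\[
\partial Z_\Sigma=\sum_pZ_\Sigma(H_pu_p)+\sum_Y\sum_\mu\nu^!\big(Z_{\Sigma'}(e_\mu)\times Z_{\Sigma''}(e^\mu)\big).
\]
In particular, $Z_\Sigma$ is a cycle if $k=0$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem dressed} at each vertex of each graph. The operators $H_p$ at the markings of $\Sigma$ give the first sum. At the half-nodes of an edge they give
\[
(H_p\otimes1+1\otimes H_{p'})P=-\Delta.
\]
The terms in which a vertex acquires a new node give $+\Delta$ on the new edge. Both contributions are sums over graphs with a distinguished edge, weighted by the inverse order of the automorphism group of the pair. So they cancel.

A neck of a vertex contributes only if it is still a neck after gluing. Cutting along it then gives a graph of $\Sigma'$ and a graph of $\Sigma''$. Each pair of such graphs arises once, and the automorphism groups agree. This gives the second sum.
\end{proof}

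\begin{lem}\label{lem add}
Let $\Sigma$ be stable, with legal states independent of $\zeta_j$, and suppose that its circle $j$ is unmarked. Let $\Sigma^+$ have one marking $x$ on that circle. Then
\begin{enumerate}
\item[(a)] $\pi_*Z_{\Sigma^+}(\partial_js_j)=\partial_jZ_\Sigma$;
\item[(b)] $Z_{\Sigma^+}(\one)[\theta\wedge\pi^*\beta]=Z_\Sigma[\beta]$ for every form $\beta$ and every $1$-form $\theta$ with $\pi_*\theta=1$.
\end{enumerate}
\end{lem}

\begin{proof}
There are two kinds of graphs of $\Sigma^+$. In the first kind, the vertex carrying $x$ is stable without $x$. Such a graph is a graph of $\Sigma$ with a chosen arc of colour $j$. In the second kind, $x$ lies on a bare disk with exactly two other special points. These are half-nodes, and they belong to different edges because $\Sigma$ is stable. Such a graph is a graph of $\Sigma$ with a chosen side, of colour $j$, of one edge.

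For (a), the first kind gives the terms of $\partial_jZ_\Sigma$ in which an extra state $s_j$ is differentiated. The second kind replaces one propagator by $P(\partial_jH_p)P=\partial_jP$. These are all the terms of the Leibniz rule.

For (b), the second kind contributes zero, since its disk carries an odd chain on a point. For the first kind, fix a graph of $\Sigma$ and its extra markings, and let $x$ run over all the resulting arcs of colour $j$. Apply \eqref{eq pullback} to each arc. Together the arcs cover a fibre of $\pi$ with degree one, so the integrals of $\theta$ over them add up to $1$.
\end{proof}

\section{Contracting the boundary circles}\label{sec contract}

\subsection{The stable case}
Let $S$ be a stable type with $k=0$, and choose a circle $j$. Let $S^+$ have one marking on this circle, and let $S^-$ be the stable type in which the circle is replaced by an internal marking. Contracting the circle defines a map $\iota\colon\Mb_{S^-}\to\Mb_S$. The space $\Mh_{S^+}$ has one neck face $\nu\colon Y\to\Mb_{S^-}$, and $\pi|_Y=\iota\circ\nu$. The orientations of the fibres of $\pi$ and $\nu$ agree.

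\begin{lem}\label{lem theta}
There are a $1$-form $\theta$ on $\Mh_{S^+}$ and a closed $2$-form $\kappa$ on $\Mb_S$ with $\pi_*\theta=1$ and $d\theta=-\pi^*\kappa$. The form $\iota^*\kappa$ represents the class $\psi$ of the new internal marking.
\end{lem}

\begin{proof}
Over a small chart the total space of $\pi$ is homotopy equivalent to a circle. By de Rham's theorem it carries a closed invariant form $\theta_\alpha$ with $\pi_*\theta_\alpha=1$. Locally on the base, $\theta_\alpha-\theta_\beta$ is the differential of a function. These functions define a \v Cech cocycle on the base, with values in the sheaf of smooth functions on the total space modulo functions pulled back from the base. This sheaf admits partitions of unity. So, after refining the cover and changing each $\theta_\alpha$ by an exact form, we have $\theta_\alpha-\theta_\beta=\pi^*a_{\alpha\beta}$. Write the cocycle of $1$-forms $a_{\alpha\beta}$ as $a_\alpha-a_\beta$, and put $\theta=\theta_\alpha-\pi^*a_\alpha$ and $\kappa=da_\alpha$.

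The restriction of $\theta$ to $Y$ is a global angular form, so $\iota^*\kappa$ represents the Euler class of $Y$. The parameter $q$ lies in the tangent line at the new marking. Since $Y$ is oriented by decreasing $\arg q$, its Euler class is $\psi$.
\end{proof}

\begin{thm}\label{thm cycle}
Let $S$ be a stable type with $k=0$ and internal states $v_1,\dots,v_l$. Then, in the homology of $\Mb_S$,
\begin{equation}\label{eq cycle}
[Z_S]=\sum_{m\ge0}\iota_*\Big(\psi^m\cap\big[Z_{S^-}\big(f_m(\zeta_j)\big)\big]\Big).
\end{equation}
Consequently
\begin{equation}\label{eq degree}
Z_S[1]=\big\langle v_1,\dots,v_l,f(\zeta_1),\dots,f(\zeta_b)\big\rangle_h.
\end{equation}
\end{thm}

\begin{proof}
Differentiating \eqref{eq branch} gives $H_{jj}\partial_js_j=\one$. The moduli space of the pointed disk with one boundary marking is a point. With states $\partial_js_j$ and $e_\mu$, its chain $Z$ is the number $\partial_j\ell(s_j;e_\mu)$. So Proposition~\ref{prop dZ} reads
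\[
\partial Z_{S^+}(\partial_js_j)=Z_{S^+}(\one)+\nu^!Z_{S^-}\big(I(\zeta_j)\big).
\]
Evaluate this on $\theta\wedge\pi^*\beta$, where $\beta$ is a closed form on $\Mb_S$. Lemmas~\ref{lem add} and \ref{lem theta} give
\begin{equation}\label{eq key}
Z_S[\beta]+\partial_jZ_S[\kappa\wedge\beta]=-Z_{S^-}\big(I(\zeta_j)\big)[\iota^*\beta].
\end{equation}
Replace $\beta$ by $\kappa^m\wedge\beta$, apply $(-\partial_j)^m$, and sum over $m\ge0$. The sum is finite, and the left-hand side telescopes to $Z_S[\beta]$. The right-hand side depends on $\zeta_j$ only through $I$. Therefore
\[
Z_S[\beta]=\sum_mZ_{S^-}\big(f_m(\zeta_j)\big)\big[\iota^*\kappa^m\wedge\iota^*\beta\big].
\]
Since $Z_S$ and $Z_{S^-}$ are cycles, this is \eqref{eq cycle}. The maps $\iota$ preserve the cotangent lines at internal markings. Applying \eqref{eq cycle} to each circle in turn gives \eqref{eq degree}.
\end{proof}

\begin{rmk}
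In rank one, for the disk with two internal markings and $\beta=1$, equation \eqref{eq key} is the open WDVV equation \eqref{eq owdvv} at $t=0$, divided by $W''$. Thus \eqref{eq key} extends open WDVV to all topological types.
\end{rmk}

\subsection{The bare cylinder}
The bare cylinder without boundary markings is unstable and needs a separate argument. Let $K(\zeta_1,\zeta_2)$ be the sum of $C_\Sigma[1]/k!$ over all stable bare cylinders, with the state $s_j$ at every marking of circle $j$. Then $K(\zeta,\zeta)=2F^o_1(0,s)$.

\begin{prop}\label{prop cyl}
We have
\[
(\partial_1+\partial_2)(K-\log\det H_{12})=-\sum_\mu\partial_1\ell(s_1;e_\mu)\,\partial_2\ell(s_2;e^\mu).
\]
\end{prop}

\begin{proof}
Let $\Sigma_j$ be the bare cylinder with a single marking, lying on circle $j$. It has two graphs: the smooth one, and a disk with three special points and a loop. Hence
\[
Z_{\Sigma_j}(\partial_js_j)[1]=\partial_jK-\operatorname{tr}(H_{12}^{-1}\partial_jH_{12})=\partial_j(K-\log\det H_{12}).
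\]
Let $\Sigma$ have one marking on each circle. The space $\Mh_\Sigma$ is a circle bundle over each of the intervals $\Mh_{\Sigma_1}$ and $\Mh_{\Sigma_2}$. Its neck face $Y$ is an oriented fibre of both bundles. A closed $1$-form $\theta$ with $\int_Y\theta=1$ therefore has integral $1$ on all fibres of both. Proposition~\ref{prop dZ} gives
\begin{align*}
0&=Z_\Sigma(\partial_1s_1,\partial_2s_2)[d\theta]\\
&=Z_\Sigma(\one,\partial_2s_2)[\theta]+Z_\Sigma(\partial_1s_1,\one)[\theta]+\sum_\mu\partial_1\ell(s_1;e_\mu)\,\partial_2\ell(s_2;e^\mu).
\end{align*}
Now apply Lemma~\ref{lem add}(b) to the first two terms.
\end{proof}

\subsection{Proof of Theorems \ref{thm main} and \ref{thm class}(a)}
Put
\[
R(t,w):=F^o(t,s+w)-\eps^{-1}\big(W(s)+\lambda\one(w)+\tfrac12W''(s)(w,w)\big).
\]
The stationary phase expansion is, by definition,
\begin{equation}\label{eq stationary}
\int e^{F^o(t,u)-\lambda\one(u)/\eps}du:=
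\frac{e^{(W(s)-\lambda\one(s))/\eps}}{\sqrt{\det W''(s)}}\,
\exp\Big(-\frac\eps2W''(s)^{-1}(\partial_w,\partial_w)\Big)e^{R(t,w)}\Big|_{w=0}.
\end{equation}
We call its logarithm the \emph{transform} of $F^o$.

\begin{proof}[Proof of Theorem~\ref{thm main}]
In $R$, regard the markings with state $s$ as extra. Then
\[
R=\frac{\ell(s;t)}\eps+F^o_1(0,s)+\sum_{v:\,b>0}\frac{\eps^{g-1}}{b!\,k!\,l!}\,C^s_v(w,\dots,w;t,\dots,t)[1],
\]
where $v$ runs over stable types and all $\zeta_j$ equal $\zeta$. The first two terms come from the pointed disk and the bare cylinder without boundary markings.

By Wick's theorem, the last sum contributes to the transform a sum over connected Feynman graphs. Their vertices are stable types, and their edges join pairs of boundary markings, with weight $\eps P$. Gluing along the edges identifies them with the graphs of the stable types $S$ with $k=0$ and $b>0$, with the labels of $S$ forgotten. The power of $\eps$ is minus the Euler characteristic of $S$. Restoring the labels and using \eqref{eq Z} and \eqref{eq degree}, this contribution is
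\[
\sum_S\frac{\eps^{2h-2+b}}{b!\,l!}Z_S(t,\dots,t)[1]
=\sum_{h,l\ge0,\ b>0}\frac{\eps^{2h-2}}{b!\,l!}\big\langle t^{\otimes l},(\eps f)^{\otimes b}\big\rangle_h
=F^c(t+\eps f)-F^c(t).
\]
This proves \eqref{eq main} with $c=F^o_1(0,s)-\frac12\log\det W''(s)$. Since $2c$ is the restriction of $K-\log\det H_{12}$ to the diagonal, Proposition~\ref{prop cyl} gives \eqref{eq c}.
\end{proof}

\begin{obs}\label{obs inj}
In rank one, with $W$ fixed, the transform is injective on series $\sum_{g\ge0}\eps^{g-1}F_g(t,u)$ with $F_0(0,u)=W(u)$. Indeed, give $\eps$ and $t$ degree one, so that a type contributes in degree $n$. A graph has degree $\sum_v(n_v+k_v/2)$, and each summand is positive. Hence, for $n\ge0$, the part of degree $n$ of the transform is the part of degree $n$ of the series, evaluated at $u=s=\zeta$, plus an expression in the parts of lower degree.
\end{obs}

\begin{proof}[Proof of Theorem~\ref{thm class}(a)]
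We have $F^o_1(0,0)=0$ by stability, so \eqref{eq c} determines $F^o_1(0,s)$ and $c$. Thus the right-hand side of \eqref{eq main} is determined by $F^c,\eta,W,\ell$. Apply Observation~\ref{obs inj}.
\end{proof}

\section{Open WDVV, the genus one TRR, and the $r$-spin case}\label{sec cors}

In this section the rank is one, and $\partial_f$ denotes the derivative of $F^c$ in the direction $f$. Let $u$ and $\lambda$ be related by $\partial_uF^o_0(t,u)=\lambda$. The coefficients of $\eps^{-1}$ and $\eps^0$ in \eqref{eq main} are
\begin{align}
F^o_0(t,u)-\lambda u&=W(s)-\lambda s+\ell(s;t)+\partial_fF^c_0(t),\label{eq g0}\\
F^o_1(t,u)-\tfrac12\log\partial_u^2F^o_0(t,u)&=c+\tfrac12\partial_f^2F^c_0(t).\label{eq g1}
\end{align}

\begin{proof}[Proof of Corollary~\ref{cor wdvv}]
Let $\widetilde{\mathcal F}(t,\lambda)$ be the critical value of $\mathcal F(t,u)-\lambda u$ as a function of $u$. Equation \eqref{eq owdvv} is equivalent to
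\[
\widetilde{\mathcal F}_{\alpha\beta}=-c^\nu_{\alpha\beta}\,\widetilde{\mathcal F}_{\nu\lambda}.
\]
This determines $\widetilde{\mathcal F}$ from its terms of order at most one in $t$. The right-hand side of \eqref{eq g0} satisfies the same equation, by the identity $f=-I-z\partial_\lambda f$ and the closed genus zero TRR. So a theory extending the CohFT has $F^o_0=\mathcal F$ exactly when $W+\ell=\mathcal F+O(t^2)$. Now use both parts of Theorem~\ref{thm class}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor trr}]
Regard \eqref{eq g1} as an identity in $(t,u)$. By assumption $\mathcal X\lambda=0$, so $\mathcal X$ annihilates $s$, $c$ and $f$. It annihilates all second derivatives of $F^c_0$, by the closed genus zero TRR. Thus $\mathcal XF^o_1=\frac12\mathcal X\log\partial_u^2F^o_0$. Differentiating $\mathcal X\partial_uF^o_0=0$ with respect to $u$ gives
\[
\mathcal X\partial_u^2F^o_0=\frac{\partial^2F^o_0}{\partial t^\alpha_d\partial u}\,\partial_u^2F^o_0,
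\]
and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor spin}]
Put $\hbar=\sqrt{-r}\,\eps$ and $G=\sum_g\eps^{g-1}G_g$. Then $e^G$ is $\Phi$ after the substitution of \S\ref{sec GD}. We use the following known facts.
\begin{itemize}
\item $\partial_uG_0$ is the $u$-derivative of the $r$-spin disk potential \cite{BCT2}. In that potential $W=-u^{r+1}/(r+1)$, and $\ell(u;\tau^a_0)$ is a multiple of $u^{a+1}$.
\item $G(0,u)=W(u)/\eps$, by the dimension constraint in \cite[\S3.2]{BCT3}.
\item $\hbar^rL$ is a monic polynomial in $\hbar\partial_x$ with coefficients in $\C[[T,\hbar]]$ \cite[Lemma 4.2]{BCT1}.
\item $\tau=e^{F^c}$ is a tau-function of $L$ \cite{FSZ}. So Sato's function
\[
e^{\sum_nT_ny^n/\hbar}\,\tau\big(T_n-\hbar/(ny^n)\big)\big/\tau(T)
\]
solves the linear equations in \eqref{eq GD}, and is an eigenfunction of $\hbar^rL$ with eigenvalue $y^r$.
\end{itemize}

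We first compute the transform $\log\Psi$ of $G$; compare \cite{Bur,BY}. The operator $L$ does not depend on $T_r$, so $\Psi$ solves the linear equations in \eqref{eq GD}. Since $u$ enters $G$ as a shift of $T_r$, the equation for $n=r$ and integration by parts show that $\Psi$ is an eigenfunction of $\hbar^rL$. The eigenvalue is a nonzero multiple of $\lambda=-s^r$. It equals $y^r$, where $y$ is the value of $\hbar\partial_x\log\Psi$ at $T=\hbar=0$. Since $ry^{r-1}\ne0$, the eigenvalue equation determines the series $\hbar\partial_x\log\Psi$ order by order from $y$. The linear equations then determine the other derivatives of $\log\Psi$. Hence $\Psi$ is Sato's function up to a factor independent of $t$:
\[
\log\Psi=\eps^{-1}\ell'(s;t)+F^c(t+\eps f')-F^c(t)+c'(s,\eps).
\]
Here $\ell'$ is linear in $t$, and the components of $f'$ are multiples of negative powers of $s$. The same holds for the components of $f$, by \eqref{eq f}. We identify $\tau^a_dz^m$ with $\tau^a_{d+m}$, and drop the components with $a=r-1$, on which $F^c$ does not depend.

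The difference $F^o_0-G_0$ is independent of $u$. By \eqref{eq g0} it equals $\ell-\ell'+\partial_{f-f'}F^c_0$. The last term is $O(t^2)$, so it and $\ell-\ell'$ are separately independent of $s$. As it involves only negative powers of $s$, we get $\partial_{f-f'}F^c_0=0$. The string equation gives
\[
\big\langle\tau^{a'}_{d'}\,\tau^{r-2-a}_0(\tau^0_0)^{d+1}\big\rangle_0=-r^{-1}\delta_{aa'}\delta_{dd'},
\]
so $f=f'$. Setting $t=0$, where $F^o=G$, we find $c=c'$. Thus $F^o$ and $G+(\ell-\ell')/\eps$ have the same transform, and they are equal by Observation~\ref{obs inj}.
\end{proof}

\begin{rmk}
The proof shows that $F^o_0=G_0$ up to a linear function of $t$. So, with this closed part, the axioms give nonzero values to some disks without boundary markings, whereas the boundary conditions of \cite{BCT2} make them vanish.
\end{rmk}

\section{Proof of Theorem \ref{thm class}(b) and Proposition \ref{prop fund}}\label{sec exist}

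In this section the rank is one, $Q$ is a number, and all chains are subanalytic. Subanalytic chains on a compact subanalytic set compute its homology, and they define currents of finite mass which satisfy Stokes' theorem; see \cite{Har} and \cite[\S9.2]{KS}. We write $\pi^!$ for the preimage under a forgetful map, oriented with the fibre first.

We define $C_{\Sigma^+}(\one)$ to be $\pi^!C_\Sigma$ if $\Sigma$ is stable, and zero otherwise. The forgetful axiom then holds. It remains to find even chains $C_\Sigma$, with the state $1\in U$ at all boundary markings, which solve \eqref{eq master}.

\subsection{The consistency of the boundary axiom}
Let $\mathcal C$ be the space of families of chains on the spaces $\Mh_\Sigma$ which are multilinear in the internal states and compatible with relabelling. We forget the labels, using the weights $1/(b!\,k!\,l!)$. Graded commutative products of elements of $\mathcal C$ are then families of chains for disconnected surfaces. Three odd operators act on them.
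\begin{itemize}
\item $\sA$ adds a boundary marking: it is the sum of $\pi^!$ over all arcs.
\item $\sG$ adds a boundary marking in the same way and glues it to one of the old boundary markings, summed over all choices.
\item $\sN$ joins two internal markings by a neck, contracting their states with $\eta$ and applying $\nu^!$. The sum is over unordered pairs of markings on different components, at least one of which is a pointed disk.
\end{itemize}
Put $\mathcal D:=\partial-Q\sA-\sG-\sN$. For even $C\in\mathcal C$ we have
\[
\mathcal De^C=\mathcal E(C)\,e^C,
\]
where the \emph{defect} $\mathcal E(C)\in\mathcal C$ is the difference between the two sides of \eqref{eq master}.

\begin{lem}\label{lem D2}
$\mathcal D^2=0$.
\end{lem}

\begin{proof}
The anticommutator of $\partial$ with a preimage operation is the difference of the two ends of the fibre. So $\partial$ anticommutes with $\sN$.

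For $\sA$, an end is a configuration in which the new marking and an old one lie on a disk with three special points. The two cyclic orders occur with opposite signs, and they coincide once the labels are forgotten.

For $\sG$, let the new point be glued to $p$ and collide with $p'$. The result is a disk with one marking, attached at the former positions of $p$ and $p'$. We obtain the same surface by exchanging $p$ with $p'$ and letting the collision happen from the other side, which reverses the sign. This includes the case $p=p'$. Hence $\partial$ anticommutes with $\sA$ and $\sG$.

Next consider a composition of two of $\sA,\sG,\sN$. Two preimage operations anticommute, and preimages commute with gluing boundary nodes. So whenever two operations can be performed in either order, the two terms cancel. A pointed disk produced by $\sA$ or $\sG$ comes from a stable pointed disk, and $\sN$ never produces a pointed disk. It follows that only two kinds of terms cannot be reordered.
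\begin{itemize}
\item In $\sG\sA$ the two new points may be glued to each other. The gluing is symmetric in these points and the double preimage is antisymmetric, so this term is zero.
\item In $\sG\sN$ the new node may cease to be a neck after the gluing. This term is zero by Observation~\ref{obs lift}.\qedhere
\end{itemize}
\end{proof}

The operator $\mathcal D$ involves at most two components at a time, so $\mathcal E$ is quadratic. Let $D_C$ be its linearization at $C$. The connected part of $\mathcal D^2e^C=0$ is the Bianchi identity
\begin{equation}\label{eq bianchi}
D_C\,\mathcal E(C)=0.
\end{equation}
Similarly, $\mathcal D^2(Be^C)=0$ shows that $D_C^2B$ is obtained by joining $B$ to $\mathcal E(C)$, using $\sG$ and $\sN$.

For a type $S$ with $k=0$, stable or not, let $\mathcal C_S=\prod_k\mathcal C_S^k$ be the part of $\mathcal C$ indexed by the stable types obtained from $S$ by adding $k$ boundary markings. Order the types $S$ lexicographically by $(n,b)$. The first three with $b>0$ are the bare disk, the pointed disk and the bare cylinder, and all the others are stable. Equation \eqref{eq master} for $(S,k)$ expresses $\partial C_S^k$ in terms of earlier types and of the $C_S^{k'}$ with $k'<k$.

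Suppose \eqref{eq master} has been solved for bare disks, and let $S$ be a later type with $b>0$. The part of $D_C$ which maps $\mathcal C_S$ to itself is
\[
D=\partial-Q\sA-\sG',
\]
where $\sG'$ attaches a bare disk carrying its chain $C$. We have $D^2=0$. The operator $\sA$ raises $k$ by one, and $\sG'$ raises it by at least two.

\subsection{Vanishing of the obstructions}

\begin{lem}\label{lem acyclic}
Suppose $Q\ne0$. If $S$ is stable and $b>0$, then $(\mathcal C_S,D)$ is acyclic. If $S$ is the bare cylinder, then its odd homology vanishes.
\end{lem}

\begin{proof}
Taking invariants of a finite group is exact, so we may label the circles and the internal markings and fix the internal states. Filter by $k$. The filtration is complete, its first page is the $\partial$-homology, and the first differential is $-Q\sA$. It suffices to prove the corresponding vanishing on the second page.

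Let $S$ be stable. For a closed subanalytic $X\subset\Mb_S$, the chains supported over $X$ form a subcomplex, and these subcomplexes satisfy the Mayer--Vietoris property. So we may assume that $X$ lies in an orbifold chart, pass to that chart, and by triangulating assume that $X$ is a simplex. By Observation~\ref{obs bundle}, the first page for $X$ is isomorphic, compatibly with $\sA$, to the first page for any of its points. Moving this point along a path, we may assume that it is a smooth surface.

The first page is now a tensor product with one factor for each circle. The compactified space of $k$ unlabelled points on a circle has the homology of a point for $k=0$, and of a circle for $k\ge1$. The operator $\sA$ sends the class of a point to the loop in which a new point travels once around the circle. This loop is nonzero in $H_1$, since the sum of the angles of the points increases along it by $2\pi$. Thus $\sA$ maps $H_0$ for $k$ points isomorphically onto $H_1$ for $k+1$ points. Each factor is therefore exact, and so is the product.

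For the bare cylinder, let the circles carry $k_1$ and $k_2$ markings. The space $\Mh_\Sigma$ is homotopy equivalent to its locus of smooth surfaces. This locus is contractible if $k_1k_2=0$. Otherwise it has the homology of a circle, and we let $\gamma_{k_1,k_2}$ generate $H_1$. Put $\gamma_{0,k_2}=0$. For $k_2\ge1$, the operator $\sA$ sends the class of a point to a combination of $\gamma_{k_1+1,k_2}$ and $\gamma_{k_1,k_2+1}$, in which the first coefficient is nonzero. By induction on $k_1$, every $\gamma_{k_1,k_2}$ is in the image of $\sA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm class}(b)]
Represent the closed classes by subanalytic cycles, linearly in the states, and average over relabellings. Put $Q=W''(0)$.

We treat the bare disks, and then the pointed disks, by induction on $k$. At each step the defect, computed with $C_S^k=0$, is an odd cycle by \eqref{eq bianchi}. The moduli spaces of these disks are contractible, so an even chain $C_S^k$ cancels the defect. By adding a zero-dimensional chain we give $C_S^k$ the degree prescribed by $W$ or $\ell$.

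Now let $S$ be a later type, and suppose \eqref{eq master} holds for all earlier ones. Let $\mathcal E_S\in\mathcal C_S$ be the defect computed with $C_S=0$. The equation to be solved is $DC_S=-\mathcal E_S$. The chain $\mathcal E_S$ is odd, and $D\mathcal E_S=0$ by \eqref{eq bianchi}. Lemma~\ref{lem acyclic} provides an even solution.
\end{proof}

\subsection{The fundamental chains}

\begin{proof}[Proof of Proposition~\ref{prop fund}]
Put $Q=0$ and $C_{h,l}=[\Mb_{h,l}]$, and write $d=\dim\Mh_\Sigma$. We shall use that a $(d-1)$-cycle supported on $\partial\Mh_\Sigma$, which is null-homologous in $\Mh_\Sigma$, is a multiple of $\partial[\Mh_\Sigma]$.

\noindent\textbf{Step 1.} Assign $\frac12[\mathrm{pt}]$ to the bare disk with three markings, and $[\mathrm{pt}]$ to the pointed disk with one boundary marking. Continue by induction on $k$ as in the previous proof. Each defect is an odd cycle of dimension $d-1$ supported on the boundary. So it is cancelled by a unique multiple of the fundamental chain, which is zero if $d$ is odd. This defines $C$ for bare and pointed disks, with $W=u^3/6$ and $\ell=ut$.

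\noindent\textbf{Step 2.} For any other type, put $C_\Sigma=0$ if some circle is unmarked. Otherwise consider the stratum of $\Mb_\Sigma$ on which every circle is cut off by a neck. It is a product of spaces of pointed disks and, unless $\Sigma$ is a bare cylinder, of $\Mb_{h,b+l}$. Its normal bundle is complex, so a multiple of the fundamental chain restricts to a multiple of the fundamental chain of the stratum. Let $C_\Sigma$ be the multiple which restricts to the product of the chains already defined.

These multiples restrict to products on all strata of surfaces with only internal nodes, as one checks by degenerating further until all circles are cut off. The boundary orientation of the blow-up of $\C$ is that of decreasing $\arg q$. Hence the defect vanishes on the neck faces. It vanishes on the faces with a contracted boundary because $C_\Sigma=0$ for such types. So it is a combination of the faces with a boundary node.

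\noindent\textbf{Step 3.} We show that the defect vanishes for bare cylinders, disks with $l=2$, and pointed cylinders, in this order and by induction on $k$. By \eqref{eq bianchi} it is an odd cycle of dimension $d-1$. It is enough to show that it is null-homologous. For then it is a multiple of $\partial[\Mh_\Sigma]$, and it vanishes on a neck face or a contracted boundary face.

Let $m$ be the number of marked circles. In the three cases $d$ equals $k$, $k+1$ and $k+2$, and $\Mh_\Sigma$ is homotopy equivalent to a torus of dimension $m-1$, $m$ and $m$ respectively. So $H_{d-1}$, with $d-1$ odd, is nonzero for only two types: the bare cylinder with one marking on each circle, and the disk with $l=2$ and $k=1$.

For both types $H_1$ is spanned by the loop $\gamma$ in which a boundary marking $x$ travels once along its circle. The neck term of \eqref{eq master} has class $\gamma$. In the nodal terms the illegal half-node moves forward, which moves $x$ backward. For the cylinder there are two such terms, each equal to one half of the fibre of the map forgetting $x$ over the nodal surface. For the disk there are two, with coefficient one, and together they form this fibre. In both cases their total class is $-\gamma$, as required.

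\noindent\textbf{Step 4.} Consider a face with a boundary node, for an arbitrary type. If a circle which avoids the node is unmarked, then all terms of \eqref{eq master} vanish on this face. Otherwise, in the normalization, cut off by a neck each circle carrying a half-node, unless it already bounds a bare or pointed disk. The piece of the surface which contains the boundary node is then a degenerate disk with $l\le2$ or a degenerate cylinder with $l\le1$. By Step 2, the coefficient of the defect on our face is a multiple of the corresponding coefficient for this piece. It vanishes by Steps 1 and 3.
\end{proof}

\begin{rmk}\label{rmk Kon}
In this theory $\lambda=s^2/2$, $H_{ij}=(s_i+s_j)/2$ and $f_m=-(2m-1)!!\,s^{-2m-1}$. For $l=0$, the only vertices of nonzero degree are disks with three special points. A trivalent ribbon graph of genus $h$ with $b$ faces has $6h-6+3b$ edges. So \eqref{eq degree}, multiplied by $(-1)^b$, becomes
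\[
\sum_\Gamma\frac{2^{-\#\mathrm{vertices}}}{|\Aut\Gamma|}\prod_{\mathrm{edges}}\frac2{s_i+s_j}
=\sum_{m_1,\dots,m_b}\ \prod_{j=1}^b\frac{(2m_j-1)!!}{s_j^{2m_j+1}}\int_{\Mb_{h,b}}\psi_1^{m_1}\cdots\psi_b^{m_b}.
\]
The sum is over such graphs with labelled faces, and $i,j$ are the faces on the two sides of an edge. This is the main identity of \cite{Kon}.
\end{rmk}

\end{document}
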